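# A counterexample to the Huijsmans–de Pagter problem, and the sharp cube-root threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huijsmans and de Pagter asked in 1992 whether a positive operator $T$ on a Banach lattice with $\sigma(T)=\{1\}$ must satisfy $T\ge I$. We show that the answer is no, even for an irreducible stochastic matrix that is a compact perturbation of the identity. We also find the exact threshold on $\ell^2$. The answer is yes if the singular values of $T-I$ are $o(n^{-1/3})$, and there is a counterexample in which they are $O(n^{-1/3})$.

## 1. Introduction

An operator on a complex Banach lattice is *positive* if it preserves the positive cone. On $\ell^p$, $p<\infty$, this means that its matrix entries are nonnegative. All operator inequalities below refer to this order.

**Problem** (Huijsmans and de Pagter [10]). If $T\ge0$ and $\sigma(T)=\{1\}$, does it follow that $T\ge I$?

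### Previous results

The answer is known to be yes in the following cases.

- The space is finite-dimensional. This follows from $\operatorname{tr}(T-I)^2=0$. The same argument works on $\ell^2$ when $T-I$ is Hilbert–Schmidt.
- $T$ is a lattice homomorphism (Schaefer, Wolff and Arendt [14]).
- $\|T^{-n}\|=O(\exp(cn^\alpha))$ for some $\alpha<1/2$ (Zhang [15]).
- $\|(T-I)^n\|^{1/n}=o(1/n)$ (Drnovšek [6]).

Counterexamples were known only without the lattice structure: in ordered Banach algebras [7] and in finite-dimensional ordered vector spaces [1]. Both papers record the original problem as open.

### New results

**Theorem A.** There is an irreducible column-stochastic matrix $T=(T_{ij})_{i,j\ge0}$, with at most three nonzero entries in each column and with $T_{00}=0$, such that $T-I$ is compact and quasinilpotent on $c_0$ and on every $\ell^p$, $1\le p\le\infty$. In particular $T\ge0$, $\sigma(T)=\{1\}$ and $T\not\ge I$.

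Write $s_1(X)\ge s_2(X)\ge\cdots$ for the singular values of $X$.

**Theorem B.** Let $T\ge0$ on $\ell^p$, $1\le p<\infty$, with $\sigma(T)=\{1\}$. If
$$\#\{i:1-T_{ii}>\varepsilon\}=o(\varepsilon^{-3})\qquad(\varepsilon\downarrow0),$$
then $T\ge I$. In particular, $T\ge I$ if $p=2$ and $s_n(T-I)=o(n^{-1/3})$.

**Theorem C.** There is $T\ge0$ on $\ell^2$ with $\sigma(T)=\{1\}$, $T\not\ge I$ and $s_n(T-I)=O(n^{-1/3})$.

Thus, for $T-I$ in the Schatten class $S_r$, the problem has a positive answer exactly when $r\le3$. The three proofs are independent.

### Method

Our constructions resemble an idea of Doumic, Escobedo and Tournus [5]. They recover a fragmentation kernel by starting the evolution at a Dirac mass, expanding the solution as a power series in time, and reading the kernel off the expansion.

We work with a one-way cascade of states, a discrete fragmentation chain, in which each state may also return mass to the first one. Start from a Dirac mass at the first state, and let $d_j$ be the exit rates. The outflow of the $n$-th state of the bare cascade has Laplace transform $\prod_{j\le n}d_j/(\lambda+d_j)$, so it begins at order $t^{n-1}$. The short-time expansion of the returning flux therefore determines the return rates one after another.

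We run this reconstruction on *artificial data*, chosen so that the resulting operator cannot have the unwanted eigenvalues. The work lies in showing that the reconstructed rates are positive.

Power series methods for the nonnegative inverse eigenvalue problem appear in [12], following [3]. Dominating a signed error by a slower positive mode is a standard device in positive realization theory [2, 13]. Identity (13) below is familiar from the theory of acyclic phase-type distributions [4].

### Standard facts

We use the following results from [9] and [11, Chapter IV].

**(F1)** Let compact operators $K_n$ converge to $K$ in norm. Take a closed disc that avoids $0$ and whose boundary avoids $\sigma(K)$. For large $n$, the operators $K_n$ and $K$ have the same number of eigenvalues in the disc, counted with algebraic multiplicity.

**(F2)** We have $s_{j+k-1}(XY)\le s_j(X)s_k(Y)$ and $s_{j+k-1}(X+Y)\le s_j(X)+s_k(Y)$. If $t_1\ge t_2\ge\dots\ge0$ and the indices $i_k$ are distinct, then $\sum_k t_k|X_{i_ki_k}|\le\sum_k t_ks_k(X)$.

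**(F3)** A quasinilpotent trace-class operator $X$ satisfies $\operatorname{tr}X=0$ and $\|(I-X)^{-1}\|\le\prod_k(1+s_k(X))$.

**(F4)** (Weinstein–Aronszajn.) Let $A$ be compact and $Qx=Ax+L(x)e$, where $L$ is a bounded functional. At each $\lambda_0\ne0$, the algebraic multiplicity for $Q$ minus that for $A$ equals the order at $\lambda_0$ of $1-L((\lambda-A)^{-1}e)$. Poles have negative order.

## 2. Proof of Theorem A

A *step* with rate $d>0$ and weight $c>0$ replaces a monic polynomial $\chi(\lambda)$ by $(\lambda+d)\chi(\lambda)-c$. Put $\mathbb D_r=\{\lambda:|\lambda+r|<r\}$.

**Lemma 1.** Let $\chi$ be a real monic polynomial of degree $m\ge1$ with all zeros in $\mathbb D_r$, and let $0<\delta<1$. There is a nonempty finite sequence of steps, with rates $d_j\le r$, that produces a polynomial $\tilde\chi$ with all zeros in $\mathbb D_{2r/3}$ and
$$\tilde\chi(0)\ge(1-\delta)\,\chi(0)\prod_j d_j .$$

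*Proof.* By scaling, assume $r=1$. Put $z=1/(\lambda+1)$, and represent a monic polynomial $\psi$ of degree $k$ by $z^k\psi(1/z-1)$. In this representation a step is
$$P\longmapsto(1-(1-d)z)P-cz^{k+1}.\tag{1}$$

Let $P(z)=\prod_i(1-(1+\lambda_i)z)$ represent $\chi$, where the $\lambda_i$ are the zeros of $\chi$. Choose $a,\beta$ with $\max_i|1+\lambda_i|<a<\beta<1$. Then $P$ has no zero in $|z|\le1/a$, and $P(1)=\chi(0)>0$.

For small $\varepsilon>0$, put
$$H(z)=(1-\beta z)P(z)-\varepsilon z^{m+1}.$$
By Rouché's theorem, $H$ has exactly one zero in $|z|\le1/a$. This zero is real and close to $1/\beta$, so it equals $1/\beta'$ with $0<\beta'<1$. Thus $H=(1-\beta'z)G$, where $G$ is a real polynomial with $G(0)=1$ and no zero in $|z|\le1/a$. Fix such an $\varepsilon$ with $2\varepsilon\le\delta(1-\beta)\chi(0)$.

Let $\Lambda$ be a Taylor polynomial of $\log G$ of high order. The entire function $e^\Lambda$ has no zeros, so a Taylor polynomial $\tilde G$ of $e^\Lambda$ of sufficiently high order has no zero in $|z|\le3$. By taking first one order and then the other large, we also arrange that $\tilde G-G=O(z^{m+1})$ at $0$, and that $\tilde G-G$ is as small as we please on $|z|\le1/a$. Since $1/\beta<1/a$, Cauchy's estimates let us assume that
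$$\tilde P:=(1-\beta'z)\tilde G=H+z^{m+1}\sum_{i\ge0}\epsilon_iz^i,\qquad\sum_i|\epsilon_i|\beta^{-i}<\varepsilon .$$
All coefficients are real, and
$$\frac{\tilde P(z)}{1-\beta z}=P(z)-\sum_{j\ge1}c_jz^{m+j},\qquad c_j=\beta^{j-1}\Big(\varepsilon-\sum_{i<j}\epsilon_i\beta^{-i}\Big)>0.\tag{2}$$

Choose $n\ge1$ with $\deg\tilde P\le m+n$. Perform $n$ steps with rate $1$ and weights $c_1,\dots,c_n$, then one step with rate $1-\beta$ and weight $c_{n+1}$. By (1), the result $\tilde\chi$ is represented by
$$(1-\beta z)\Big(P-\sum_{j\le n}c_jz^{m+j}\Big)-c_{n+1}z^{m+n+1}.$$
By (2), this polynomial agrees with $\tilde P$ modulo $z^{m+n+2}$. Both have degree at most $m+n+1$, so they are equal.

Every zero of $\tilde\chi$ therefore equals $\beta'-1$ or satisfies $|\lambda+1|<1/3$. In both cases it lies in $\mathbb D_{2/3}$. Finally, $\tilde\chi(0)=\tilde P(1)\ge(1-\beta)\chi(0)-2\varepsilon$. ∎

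*Proof of Theorem A.* Start with $d_0=1$ and $\chi_0=\lambda+1$. Apply Lemma 1 successively with $r=(2/3)^n$ and $\delta=2^{-n-2}$, for $n=0,1,\dots$. This gives
$$\chi_k=(\lambda+d_k)\chi_{k-1}-c_k,\qquad c_k>0,\quad0<d_k\le1,\quad d_k\to0,$$
and indices $k_n\to\infty$ such that all zeros of $\chi_{k_n}$ lie in $\mathbb D_{(2/3)^n}$.

The numbers $\pi_k=\chi_k(0)/(d_0\cdots d_k)$ decrease strictly from $\pi_0=1$. Along $(k_n)$ they are at least $\prod_n(1-2^{-n-2})\ge1/2$. Hence $\pi_k\ge1/2$ for all $k$.

Set $b_0=1$ and $\gamma_0=0$. For $k\ge1$, set
$$b_k=\frac{\chi_k(0)}{\chi_{k-1}(0)}>0,\qquad\gamma_k=\frac{c_k}{\chi_{k-1}(0)}>0 .$$
Then $b_k+\gamma_k=d_k$ and $c_k=\gamma_kb_0\cdots b_{k-1}$. Also
$$\gamma_k=d_k(1-\pi_k/\pi_{k-1})\le2(\pi_{k-1}-\pi_k),$$
so $\sum_k\gamma_k<\infty$. Define matrices $Q$ and $T$ by
$$Qe_k=-d_ke_k+b_ke_{k+1}+\gamma_ke_0,\qquad T=I+Q.$$
The matrix $T$ is column-stochastic and irreducible, and $Te_0=e_1$.

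Let $Q_k$ be the section of $Q$ on the indices $0,\dots,k$. Expansion along the last column gives
$$\det(\lambda-Q_k)=(\lambda+d_k)\det(\lambda-Q_{k-1})-\gamma_kb_0\cdots b_{k-1}.$$
Hence $\det(\lambda-Q_k)=\chi_k$.

Extend $Q_k$ by zero. The matrix $Q-Q_k$ is the sum of a diagonal matrix, a weighted shift and a single row. So on $c_0$ and on each $\ell^p$,
$$\|Q-Q_k\|\le2\sup_{j\ge k}d_j+\sum_{j>k}\gamma_j\longrightarrow0 .$$
Thus $Q$ is compact. The spectral radius of $Q_{k_n}$ is at most $2(2/3)^n$, so (F1) shows that $Q$ has no nonzero eigenvalue. Therefore $\sigma(Q)=\{0\}$. ∎

## 3. Proof of Theorem B

Put $d_i=1-T_{ii}$. Positivity gives $T_{ii}\le r(T)=1$, so $d_i\ge0$. We must show that every $d_i$ vanishes.

The second assertion of the theorem follows from the first. Indeed, if $n$ of the $d_i$ exceed $\varepsilon$, then (F2) gives $n\varepsilon\le\sum_{k\le n}s_k(T-I)=o(n^{2/3})$. Hence $n=o(\varepsilon^{-3})$.

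Suppose that $d_o>0$ for some index $o$.

**Step 1: reduction to one class.** Restrict the matrix $T$ to the communicating class $\mathcal C$ of $o$. This does not change $(T^n)_{ij}$ for $i,j\in\mathcal C$. The restriction, still called $T$, has spectral radius at most $1$ and satisfies
$$|((I-T)^n)_{ij}|^{1/n}\to0\qquad(i,j\in\mathcal C).\tag{3}$$
If $\mathcal C$ were finite, $I-T$ would be nilpotent with positive trace. So $\mathcal C$ is infinite.

**Step 2: a change of weights.** There are strictly positive sequences $h,\nu$ with $Th\le h$ and $\nu T\le\nu$. To obtain $h$, normalize $(\lambda-T)^{-1}e_o$, for $\lambda>1$, to have $o$-th coordinate $1$. These vectors satisfy $Th^\lambda\le\lambda h^\lambda$. By irreducibility, each coordinate is bounded above and away from $0$ as $\lambda\downarrow1$. Take a coordinatewise subsequential limit and use Fatou's lemma. The same argument for the transpose gives $\nu$.

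Irreducibility and $Th\le h$ imply $d_i>0$ on $\mathcal C$. By hypothesis we can label $\mathcal C$ so that
$$d_1\ge d_2\ge\dots>0,\qquad d_n=o(n^{-1/3}).$$

Put $g_i=\sqrt{\nu_i/h_i}$, and define
$$P_{ii}=0,\qquad P_{ij}=\frac{g_iT_{ij}}{g_j\sqrt{d_id_j}}\quad(i\ne j).$$
The sequence $w_i=\sqrt{d_i\nu_ih_i}$ satisfies $Pw\le w$ and $wP\le w$. By Schur's test, $\|P\|\le1$ on $\ell^2$.

Let $D=\operatorname{diag}(d_i)$ and
$$H=D^{1/2}(I-P)D^{1/2}.$$
Then $\operatorname{Re}\langle Hx,x\rangle\ge0$ for all $x$, and $s_k(H)=o(k^{-1/3})$ by (F2). Moreover $(H^n)_{ij}=g_i((I-T)^n)_{ij}/g_j$. By (3), every matrix entry of the resolvent of $H$ extends holomorphically to $\mathbb C\setminus\{0\}$. All Riesz projections of the compact operator $H$ at nonzero points therefore vanish, so $H$ is quasinilpotent.

**Step 3: a regularized cubic trace.** We claim that
$$\sum_{i\le n}(H^3)_{ii}\longrightarrow0.\tag{4}$$
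Put $\varepsilon=n^{-1/3}$ and $V=\varepsilon(\varepsilon+H)^{-1}$. Then $\|V\|\le1$ and $HV=\varepsilon(I-V)$. The operator $X=H^3(I-V)=H^4V/\varepsilon$ is trace class and quasinilpotent, so $\operatorname{tr}X=0$. Hence
$$\sum_{i\le n}(H^3)_{ii}=\varepsilon\sum_{i\le n}\big(H^2(I-V)\big)_{ii}-\sum_{i>n}X_{ii}.$$
By (F2), the first term on the right has modulus at most $2n^{-1/3}\sum_{k\le n}s_k(H^2)=o(1)$.

For the second term, write $X=D^{1/2}ZD^{1/2}$, where
$$Z=(I-P)D^{1/2}YD^{1/2}(I-P),\qquad Y=H(I-V)=H^2V/\varepsilon .$$
The two expressions for $Y$ give $s_k(Z)\le C\min(k^{-2/3},\,n^{1/3}/k)$, with $C$ independent of $n$ and $k$. Thus
$$\sum_{i>n}|X_{ii}|\le\sum_kd_{n+k}s_k(Z)\le3Cn^{1/3}d_n+Cn^{1/3}\sum_{k>n}\frac{d_k}k=o(1).$$
This proves (4).

**Step 4: positivity.** Let $\tau_{ijk}=P_{ij}P_{jk}P_{ki}$. Expand the cube of $H=D-D^{1/2}PD^{1/2}$. Terms with one factor $P$ have zero diagonal, and terms with two are nonnegative. So
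$$(H^3)_{ii}\ge d_i^3-\sum_{j,k}d_id_jd_k\tau_{ijk}.$$
Sum over $i\le n$. By (F2), the triples with $j>n$ contribute at most
$$d_n\sum_{i\le n}d_i(P^2DP)_{ii}\le d_n\sum_{i\le n}d_i^2=o(1).$$
The same bound holds for the triples with $k>n$. For the remaining triples, use $d_id_jd_k\le(d_i^3+d_j^3+d_k^3)/3$ and the cyclic symmetry of $\tau$. We obtain
$$\sum_{i\le n}(H^3)_{ii}\ge\sum_{i\le n}d_i^3\big(1-(P^3)_{ii}\big)-o(1).$$

Every summand on the right is nonnegative. By (4), $(P^3)_{ii}=1$ for all $i$. Since $P$ is a contraction, $P^3=I$, and so $P$ is unitary. A nonnegative unitary matrix is a permutation matrix. An irreducible permutation with $P^3=I$ acts on at most three points, whereas $\mathcal C$ is infinite. This contradiction proves Theorem B. ∎

## 4. Proof of Theorem C

The last proof suggests building an extremal example from nearly closed 3-cycles. Their nonreal eigenvalues make an angle close to $\pi/6$ with the negative axis. We first construct artificial data with poles in such positions, and then reconstruct the operator.

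Throughout this section, $N$ is a sufficiently large integer. The constants $c,C>0$ are absolute, in particular independent of $N$, and may change from line to line. We use both $\lambda$ and $u=-1/\lambda=\xi+i\eta$ as variables. For $j,n\ge N$, put
$$u_j=j^4,\qquad d_j=j^{-4},\qquad z_j=\frac{d_j}{\lambda+d_j}=\frac u{u-u_j},\qquad B_n=\prod_{j=N}^nz_j,$$
and let $B_{N-1}=1$. Also put
$$F_0=\sum_{j\ge N}j^{-2}z_j,\qquad W=\prod_{j\ge N}\Big(1-\frac u{u_j}\Big),\qquad R=\tfrac45u_N,\qquad g=u^3-R^2u .$$
Finally, let $q(u)=(\xi^2-3\eta^2)/R^2$ if $\xi>\sqrt3|\eta|$, and let $q(u)=0$ otherwise.

### 4.1. The artificial data

**Lemma 2.** There is an entire function $\Phi(u)$, real on $\mathbb R$, with $\frac12\le\Phi(0)\le2$ and the following properties.

**(a)** Its zeros are simple. They are the points $u_j$, $j\ge N$, and nonreal points $\zeta$ with $0.95<q(\zeta)<1.05$ and $|\Phi'(\zeta)|\ge c$. At most $Ct^3$ of the points $\zeta$ have $|\zeta|\le t$.

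**(b)** On $\{q\le0.8\}$ we have $|F_0|\le\frac12$ and $|1/\Phi-1+F_0|\le Ce^{-R}/(1+|u|)$.

**(c)** For each $n\ge N$ there is $\xi_n\in[\frac35u_n,\frac35u_n+1]$, with $\operatorname{dist}(\xi_n,\mathbb Z)\ge\frac14$, such that $\Phi$ has no zero on the line $\xi=\xi_n$ and
$$\int_{\xi=\xi_n,\ q>0.8}\frac{|du|}{|\Phi|}\le Cu_n^6 .$$

*Proof.* Let $U=\{q<1.3\}$ and $V=\{q>0.7\}$.

After scaling by $1/R$, the closure of $U$ is a fixed set. It is disjoint from the ray $[5/4,\infty)$ and shares no asymptotic direction with it. Hence $|u-u_j|\ge c(|u|+u_j)$ on $U$. It follows that on $U$
$$|F_0|\le C/N\le\tfrac12,\qquad|F_0'|\le C,\qquad|W'/W|\le C.$$
The domain $U$ lies on one side of a $\sqrt3$-Lipschitz graph. So the branch $\ell=\log(W(1-F_0))$ with $\ell(0)=0$ is well defined and $C$-Lipschitz on $U$. It is real on $U\cap\mathbb R$.

The set $V$ is convex, and on it
$$R/2\le\xi\le|u|\le2\xi,\qquad\operatorname{Re}g=R^2\xi(q-1),\qquad\operatorname{Re}g'\ge R^2 .$$
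In particular $|g(u)-g(u')|\ge R^2|u-u'|$ on $V$. On $U\cap V$, the function $h=g+\ell$ therefore satisfies
$$|h(u)-h(u')|\ge|u-u'|,\qquad|h|\le C|u|^3,\qquad\operatorname{Re}h=R^2\xi(q-1)+O(\xi).\tag{5}$$

Fix smooth functions $\theta_1,\theta_2:\mathbb R\to[0,1]$ such that

- $\theta_1=1$ on $(-\infty,1.1]$ and $\theta_1=0$ on $[1.2,\infty)$;
- $\theta_2=0$ on $(-\infty,0.8]$ and $\theta_2=1$ on $[0.9,\infty)$.

Define the smooth function
$$\Phi_0=\frac{\theta_1(q)}{1-F_0}+\theta_2(q)We^g,$$
where the first term is $0$ outside $U$. On $U\cap V$ we have $\Phi_0=(\theta_1(q)+\theta_2(q)e^h)/(1-F_0)$. There, (5) gives
$$|e^h|\le e^{-cR^2|u|}\ \text{ if }q\le0.95,\qquad|e^h|\ge e^{cR^2|u|}\ \text{ if }q\ge1.05.\tag{6}$$

So the zeros of $\Phi_0$ are the $u_j$ and the solutions $\zeta$ of $e^h=-1$ with $0.95<q<1.05$. The function $\Phi_0$ is holomorphic near each of them. The points $\zeta$ are nonreal because $h$ is real on the real axis. By (5) we have $|h'|\ge1$, and $h$ maps the points $\zeta$ with $|\zeta|\le t$ injectively to odd multiples of $\pi i$ of modulus at most $Ct^3$. Thus (a) holds for $\Phi_0$.

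Next we prove (c) for $\Phi_0$. By (5), (6) and the substitution $w=h(u)$, for $t\ge1$,
$$\iint_{U\cap V,\ |u|\le t}\frac{dA}{|\Phi_0|}\le Ct^2+C\iint_{|w|\le Ct^3}\frac{dA(w)}{|1+e^w|}\le Ct^6 .\tag{7}$$
On a vertical line with $\operatorname{dist}(\xi,\mathbb Z)\ge\frac14$ we have $|W'/W|\le\sum_j|\xi-j^4|^{-1}\le C$. Integrating from $\xi+i\xi\in U$ gives $\log|W|\ge-C\xi$ on the part of the line where $q\ge1.2$. Hence $|\Phi_0|=|We^g|\ge1$ on that part. Fubini's theorem and (7) with $t=2u_n$ now give (c) for $\Phi_0$.

It remains to make $\Phi_0$ holomorphic. Put $f=\bar\partial\Phi_0/\Phi_0$, with $f=0$ near the zeros of $\Phi_0$. This function is smooth and is supported where $q\in[0.8,0.9]\cup[1.1,1.2]$. There (6) gives
$$|f|\le C|u|e^{-cR^2|u|}\le e^{-R-|u|}.$$
Its Cauchy transform
$$v(u)=\frac1\pi\iint\frac{f(w)}{u-w}\,dA(w)$$
satisfies $\bar\partial v=f$, $v(\bar u)=\overline{v(u)}$ and $|v|\le Ce^{-R}/(1+|u|)$. Thus $\Phi=\Phi_0e^{-v}$ is entire and inherits (a) and (c). Property (b) and the bound on $\Phi(0)$ hold because $\Phi_0=1/(1-F_0)$ on $\{q\le0.8\}$ and $\Phi_0(0)=1$. ∎

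### 4.2. Reconstructing the rates

Define
$$F(\lambda)=1-\frac{\Phi(0)}{\Phi(-1/\lambda)} .$$
List the zeros of $\Phi$ in the upper half-plane as $\zeta_1,\zeta_2,\dots$, in order of nondecreasing modulus, and put $x_m=-1/\zeta_m$. On $\mathbb C\setminus\{0\}$, the function $1-F$ has no zeros. Its poles there are simple and are exactly the points $-d_j$, $x_m$ and $\bar x_m$.

The sequence $(\xi_n)$ is increasing, and $\operatorname{Re}\zeta_m\ge0.77u_N>\xi_N$. Let $k_m$ be the largest $n$ with $\xi_n<\operatorname{Re}\zeta_m$. Then
$$u_{k_m}\ge1.1u_N,\qquad\tfrac35u_{k_m}\le|\zeta_m|\le2u_{k_m},\qquad m\le C|\zeta_m|^3 .\tag{8}$$

**Lemma 3.** For $\lambda>0$ there is an absolutely convergent expansion
$$F=\sum_{n\ge N}a_nB_n+\sum_mB_{k_m}\Big(\frac{\alpha_m}{\lambda-x_m}+\frac{\bar\alpha_m}{\lambda-\bar x_m}\Big),\tag{9}$$
whose coefficients satisfy
$$|\alpha_m|\le Ce^{-ck_m},\qquad cn^{-4}\le a_n\le1,\qquad a_j\le2(j/n)^4a_n\quad(j\ge n).\tag{10}$$

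*Proof.* If $\xi\ge\frac35u_n$ and $j\le n$, then
$$|z_j|^{-2}=1-\frac{u_j(2\xi-u_j)}{|u|^2}\le1-\frac{u_ju_n}{5|u|^2}.$$
So $|B_n|^{-1}\le|B_{n-1}|^{-1}\le1$ on this half-plane. If $u_n\ge1.1u_N$, at least $cn$ indices $j\in[N,n-1]$ have $u_j\ge u_n/1.1$. Hence
$$|B_{n-1}|^{-1}\le e^{-cn}\qquad\text{if }u_n\ge1.1u_N,\quad\xi\ge\tfrac35u_n,\quad|u|\le2u_n.\tag{11}$$

Let $\Gamma_n$ be the positively oriented circle in the $\lambda$-plane with diameter $[-1/\xi_n,0]$. It corresponds to the line $\xi=\xi_n$. By Lemma 2(b), $F$ is bounded near $0$ on and outside $\Gamma_n$. The residue theorem therefore applies outside these circles and between them. For $\lambda>0$, set
$$I_n=\frac{B_{n-1}(\lambda)}{2\pi i}\oint_{\Gamma_n}\frac{F(w)\,dw}{B_{n-1}(w)(\lambda-w)},\qquad a_n=\frac{u_n}{2\pi i}\oint_{\Gamma_n}\frac{F(w)}{B_{n-1}(w)}\,dw .$$
The $a_n$ are real by symmetry. Since $F(\infty)=0$ and $F$ has no pole outside $\Gamma_N$, we have $I_N=F(\lambda)$.

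Insert into $I_n$ the identity
$$\frac{B_{n-1}(\lambda)}{B_{n-1}(w)(\lambda-w)}=\frac{u_nB_n(\lambda)}{B_{n-1}(w)}+\frac{B_n(\lambda)}{B_n(w)(\lambda-w)},$$
and move the contour of the last term to $\Gamma_{n+1}$. Any real pole $-d_j$ of $F$ between the circles has $j\le n$, so it is cancelled by $1/B_n$. We get
$$I_n=a_nB_n+B_n\sum_{m:\,k_m=n}\Big(\frac{\alpha_m}{\lambda-x_m}+\frac{\bar\alpha_m}{\lambda-\bar x_m}\Big)+I_{n+1},\qquad\alpha_m=\frac{\operatorname{Res}_{x_m}F}{B_{k_m}(x_m)} .$$
The residue has modulus $\Phi(0)/|\zeta_m^2\Phi'(\zeta_m)|\le C$. So (8) and (11) give the bound on $\alpha_m$.

By Lemma 2(b) and (c), the integral in $I_n$ grows at most polynomially in $n$. The factor $B_{n-1}(\lambda)$ decays faster than exponentially. Thus $I_n\to0$, which gives (9). Absolute convergence will follow from (8) and (10).

To estimate $a_n$, write $\kappa=\Phi(0)$ and
$$F=(1-\kappa)+\kappa F_0-\kappa(1/\Phi-1+F_0).$$
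The constant contributes nothing to $a_n$, because $1/B_{n-1}$ is a polynomial in $w$. The series for $F_0$ converges uniformly on $\Gamma_n$, so the second term contributes $\kappa a_n^0$, where
$$a_n^0=u_n\sum_{j\ge n}j^{-6}\prod_{i=N}^{n-1}\Big(1-\frac{u_i}{u_j}\Big).$$
The sequence $a_n^0/u_n$ is decreasing, and $a_n^0\le C/n$. For $j=\lceil2n^{5/4}\rceil$ the product is at least $15/16$. This single term gives $a_n^0\ge cn^{-7/2}$.

Finally,
$$|a_n-\kappa a_n^0|\le Cu_n\int_{\xi=\xi_n}\frac{|1/\Phi-1+F_0|}{|B_{n-1}|}\frac{|du|}{|u|^2}\le\frac{Ce^{-R}}{u_n}+Cu_n^6e^{-cn}.\tag{12}$$
The first term on the right bounds the part of the line where $q\le0.8$, by Lemma 2(b). The part where $q>0.8$ is empty unless $u_n\ge1.1u_N$. On that part we used (11), Lemma 2(c), and the bound $|F_0|\le C|u|$, which holds because $\operatorname{dist}(\xi_n,\mathbb Z)\ge\frac14$.

By (12), $a_n/(\kappa a_n^0)\to1$ as $N\to\infty$, uniformly in $n\ge N$. This proves (10). ∎

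### 4.3. Adding long jumps

The small signed terms in (9) must be covered by positive matrix entries. We create these entries by adding weak forward jumps to the cascade. Define
$$f_N=z_N,\qquad f_j=z_j\Big(f_{j-1}+j^{-9}\sum_{i=N}^{j-1}f_i\Big)\quad(j>N).$$

**Lemma 4.** There are real numbers $t_{kl}$ and $\gamma_j$, with $|t_{kl}|\le2$ and $a_j/2\le\gamma_j\le2a_j$, such that for $\lambda>0$
$$B_k=\sum_{l=N}^kt_{kl}f_l,\qquad\sum_j\gamma_jf_j=\sum_na_nB_n .$$

*Proof.* For $l<j$ and $\theta=d_j/d_{l+1}\in(0,1]$, we have
$$z_jB_l=\theta B_{l+1}+(1-\theta)z_jB_{l+1}.\tag{13}$$
By iteration, $z_jB_l$ is a convex combination of $B_{l+1},\dots,B_j$. Hence $f_j=\sum_{l=N}^jS_{jl}B_l$, with $S_{jl}\ge0$ and $S_{jj}\ge1$.

Put $M_j=\sum_lS_{jl}(1+j-l)^6$, so that $M_N=1$. If $l\le i<j$ and $l'>l$, then $1+j-l'\le(j-i)(1+i-l)$. So $z_jf_i$ contributes at most $(j-i)^6M_i$ to this weighted sum, and
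$$M_j\le M_{j-1}+j^{-2}\max_{i<j}M_i .$$
Thus $M_j\le e^{1/N}$. The nonnegative matrix $E=S-I$ therefore satisfies $\sum_lE_{jl}(1+j-l)^6\le2/N$. By the Neumann series, the entries $t_{kl}$ of $S^{-1}$ have modulus at most $2$.

By (10) and $j/l\le1+j-l$, the row vector $a=(a_n)$ satisfies
$$(aE)_l\le\frac{4a_l}N\sum_{j\ge l}(1+j-l)^{-2}\le\frac8Na_l .$$
So $\gamma=\sum_{r\ge0}(-1)^raE^r$ satisfies $a/2\le\gamma\le2a$ and $\gamma S=a$. Tonelli's theorem gives the last identity. ∎

### 4.4. The operator

Put $j_m=m+\lceil|\zeta_m|\rceil$. These integers are distinct, and $k_m<j_m\le Ck_m^{12}$ by (8). Choose $\beta_m$ with $\beta_m^2=\alpha_m$. We have $|\beta_m|\le Ce^{-ck_m}$, $k_m\ge N$ and $\gamma_jd_j\ge cj^{-8}$. So for large $N$ and all $m$,
$$4|\beta_m|\le j_m^{-9},\qquad2|\beta_m|\le\gamma_{j_m}d_{j_m}.\tag{14}$$
Writing $\zeta_m=\xi+i\eta$, we also have
$$-\operatorname{Re}x_m-\sqrt3\,|\operatorname{Im}x_m|=\frac{R^2q(\zeta_m)}{(\xi+\sqrt3|\eta|)\,|\zeta_m|^2}\ge|\zeta_m|^{-4}\ge d_{j_m}.\tag{15}$$
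Now fix $N$.

Consider the $\ell^2$ space with coordinates $y_j$ ($j\ge N$) and $w_m^\pm$. Define an operator $A$ by the following formulas, where primes denote the coordinates of the image:
$$\begin{aligned}
y_N'&=-d_Ny_N,\\
y_j'&=-d_jy_j+d_{j-1}y_{j-1}+j^{-9}\sum_{l<j}d_ly_l\qquad(j>N),\\
(w_m^+)'&=x_mw_m^++\beta_m\sum_{l\le k_m}t_{k_ml}\,d_ly_l,\\
(w_m^-)'&=\bar x_mw_m^-+\bar\beta_m\sum_{l\le k_m}t_{k_ml}\,d_ly_l .
\end{aligned}$$
Let $e$ be the unit vector of the coordinate $y_N$, and put
$$L=\sum_j\gamma_jd_jy_j+\sum_m(\beta_mw_m^++\bar\beta_mw_m^-),\qquad Q=A+L(\cdot)\,e .$$

**Singular values.** Apart from the diagonal entries $x_m$ and $\bar x_m$, the entries of $A$ and of $Q$ are absolutely summable. So each operator is a trace-class perturbation of a diagonal operator with nonzero entries $x_m,\bar x_m$. By (8), $|x_m|\le Cm^{-1/3}$. Hence $A$ and $Q$ are compact, and $s_n(Q)=O(n^{-1/3})$ by (F2).

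**Spectrum.** Order the coordinates by placing $w_m^\pm$ directly after $y_{j_m}$. Then $A$ is lower triangular, with distinct diagonal entries $-d_j$, $x_m$, $\bar x_m$. By (F1) applied to its finite sections, these are exactly its nonzero eigenvalues, and each is algebraically simple.

For $\lambda>0$, forward substitution shows that $(\lambda-A)^{-1}e$ has coordinates
$$y_j=\frac{f_j}{d_j},\qquad w_m^+=\frac{\beta_mB_{k_m}}{\lambda-x_m},\qquad w_m^-=\frac{\bar\beta_mB_{k_m}}{\lambda-\bar x_m}.$$
Lemmas 3 and 4 give $L((\lambda-A)^{-1}e)=F(\lambda)$. This identity extends meromorphically to $\mathbb C\setminus\{0\}$. There, $1-F$ has no zeros and has a simple pole at each eigenvalue of $A$. By (F4), $\sigma(Q)=\{0\}$.

**Positivity.** Let $\omega=e^{2\pi i/3}$. For each $m$, replace the three coordinates $(y_{j_m},w_m^+,w_m^-)$ by
$$v_{m,r}=3^{-1/2}\big(y_{j_m}+\omega^rw_m^++\omega^{-r}w_m^-\big),\qquad r=0,1,2 .$$
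This change of coordinates is unitary, and $y_{j_m}=3^{-1/2}\sum_rv_{m,r}$. Call this triple *site* $j_m$. Every other site $j$ consists of the single coordinate $y_j$. In the new coordinates, the entries of $Q$ are as follows.

1. Within site $j_m$, they are $\frac13\big(-d_{j_m}+2\operatorname{Re}(\omega^{r-r'}x_m)\big)$. For $r\ne r'$ these are nonnegative by (15).
2. From a site $l<j_m$ to $v_{m,r}$, they are positive multiples of
$$\mathbf 1_{\{l=j_m-1\}}+j_m^{-9}+2\operatorname{Re}(\omega^r\beta_m)\,t_{k_ml},$$
where $t_{kl}=0$ for $l>k$. These are nonnegative by (14).
3. From $v_{m,r}$ to $y_N$, the entry is $3^{-1/2}\big(\gamma_{j_m}d_{j_m}+2\operatorname{Re}(\omega^{-r}\beta_m)\big)$. This is nonnegative by (14).
4. Every other off-diagonal entry is zero or a positive multiple of a nonnegative coefficient linking two $y$-coordinates.

All diagonal entries are real and at least $-1$. Site $N+1$ is a single coordinate, with diagonal entry $-d_{N+1}<0$. So in the new coordinates $T=I+Q$ satisfies $T\ge0$ and $T\not\ge I$. This proves Theorem C. ∎

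## 5. Consequences

**Nonatomic spaces.** The problem also has a negative answer on $L^p(0,1)$ for every $1\le p\le\infty$. Identify this lattice with $\ell^p(L^p(0,1))$, and let the matrix of Theorem A act on the outer index. By Schur's test, the norm of $(T-I)^n$ on this space is at most the larger of its norms on $\ell^1$ and $\ell^\infty$. So $T-I$ is again quasinilpotent, and it is not positive.

**Finite matrices.** For every $\varepsilon>0$ there is a finite stochastic matrix with a zero diagonal entry and with all eigenvalues within $\varepsilon$ of $1$. Take $I+Q_{k_n}$ from Section 2 with $n$ large, and add one absorbing state to receive the missing mass. Thus the finite-dimensional theorem has no stability estimate that is independent of the dimension.

**Markov groups.** Let $K(M)$ be the supremum of $\|Q\|$ over bounded Markov generators on $\ell^1$ with $\|e^{-Q}\|\le M$. Glück [8] proved that $K(M)<\infty$, answering a question of Kingman. The generator in Theorem A has $\|Q\|=2$ and $\|e^{-tQ}\|=e^{o(t)}$ as $t\to\infty$. Applying the definition to $tQ$ with $t=a\log M$, for arbitrary fixed $a>0$, gives
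$$K(M)/\log M\to\infty\qquad(M\to\infty).$$

**Growth conditions.** The operator of Theorem C satisfies
$$\|(T-I)^n\|^{1/n}=O(n^{-1/3}),\qquad\|T^{-n}\|\le\exp(Cn^{3/4}).$$
To see this, apply (F3) to $w^4Q^4$ and use $(I-wQ)^{-1}=\sum_{r=0}^3(wQ)^r\,(I-w^4Q^4)^{-1}$. This gives $\|(I-wQ)^{-1}\|\le Ce^{C|w|^3}$. The first bound is Cauchy's estimate on $|w|=n^{1/3}$. The second follows by integrating $(1+\lambda)^{-n}(\lambda-Q)^{-1}$ over $|\lambda|=\frac12n^{-1/4}$.

So Zhang's theorem fails for $\alpha=3/4$. We do not decide the range $1/2\le\alpha<3/4$.
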